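\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem~\ref{thm:E}}
\newtheorem*{thmB}{Theorem~\ref{thm:I}}
\newtheorem*{thmC}{Theorem~\ref{thm:linear}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}\newcommand{\Sph}{\mathbb S}\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}\newcommand{\bK}{\mathbf K}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
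\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fg}{\mathfrak g}
\newcommand{\pic}{\mathfrak{pic}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tot}{Tot}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\TC}{TC}\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator*{\colim}{colim}

\title{Gross--Hopkins duality at all primes and heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Gross--Hopkins dual $I$ of the $K(n)$-local sphere for every prime $p$ and every height $n$. The Dieudonn\'e module of a height $n$ formal group $\Gamma$ defines, through the algebraic $K$-theory of $\Z_p$ and Clausen's $J$-homomorphism, a $p$-adic sphere $S^\Gamma$ with a continuous action of the Morava stabilizer group. We prove that $IE_n$ is equivariantly $E_n\otimes S^{-\Gamma}$, and that $I$ is the twist of the $K(n)$-local sphere by $S^{\fg-\Gamma}$, where $\fg$ is the adjoint representation. As an application, $I\simeq\Sigma^{n^2-n}S\langle\det\rangle$ whenever $p>2n$.
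\end{abstract}
\maketitle

\section{Introduction}

Let $E_n$ be the Lubin--Tate spectrum of the Honda formal group $\Gamma=\Gamma_n$ over $k=\F_{p^n}$, with its action of the extended Morava stabilizer group $\G_n$. The Gross--Hopkins dual of a $K(n)$-local spectrum $Y$ is
\[
IY=F(M_nY,I_{\Q/\Z})\simeq F(Y,I),\qquad I=IS^0 .
\]
Hopkins and Gross computed the Morava module of the dualizing spectrum $I$ \cite{HG,Str}. Their result says that
\begin{equation}\label{eq:HG}
I\simeq\Sigma^{n^2-n}S\langle\det\rangle\otimes P_n
\end{equation}
for some $P_n$ in the exotic Picard group, that is, for some invertible spectrum that Morava modules cannot distinguish from the sphere.

When $2p-2\ge n^2$ and $p-1\nmid n$, the exotic Picard group vanishes by sparseness, and \eqref{eq:HG} determines $I$. At small primes it does not. The factor $P_n$ is non-trivial for $(n,p)=(1,2)$, and Goerss and Henn identified it for $(n,p)=(2,3)$ \cite{GH}. At larger heights, information has come from finite subgroups of $\G_n$. Barthel, Beaudry and Stojanoska computed the duals of the higher real $K$-theories at height $p-1$ \cite{BBS}. At $p=2$, Heard, Li and Shi proved that $IE_n\simeq\Sigma^{4+n}E_n$ equivariantly for the central subgroup $C_2$, and deduced that $P_n$ is never trivial \cite{HLS}.

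In this paper we compute $IE_n$ equivariantly for the whole of $\G_n$, with no restriction on $p$ or $n$. The answer involves a $p$-adic $n$-sphere $S^\Gamma$ with a continuous action of the stabilizer group. Here is its definition in brief. The Frobenius of the Dieudonn\'e module $M$ of $\Gamma$ is an isomorphism up to a cokernel of length one. This makes $[M]$ a homotopy fixed point of Frobenius on the $p$-adic $K$-theory of the Witt vectors, and so produces a map from the classifying space of the stabilizer group to $K(\Z_p)^\wedge_p$. We then apply the $p$-adic $J$-homomorphism of Clausen \cite{ClJ}.

\begin{thmA}
For every $p$ and $n$, there is an equivalence $IE_n\simeq E_n\otimes S^{-\Gamma}$ of $E_n$-modules with continuous $\G_n$-action.
\end{thmA}

A sphere $S^V$ with such an action gives an invertible $K(n)$-local spectrum $S\langle V\rangle=(E_n\otimes S^V)^{h\G_n}$. Thus $I(E_n^{hF})\simeq E_n^{hF}\otimes S\langle-\Gamma\rangle$ for every finite subgroup $F\subset\G_n$.

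The corresponding problem for Spanier--Whitehead duality was solved by Beaudry, Goerss, Hopkins and Stojanoska \cite{BGHS} and Clausen \cite{ClLin}, who showed that $DE_n\simeq E_n\otimes S^{-\fg}$ for the adjoint representation $\fg$. Comparing the two duals identifies $I$ itself, including its exotic factor.

\begin{thmB}
For every $p$ and $n$, there is an equivalence $I\simeq S\langle\fg-\Gamma\rangle$.
\end{thmB}

The formula turns questions about $P_n$ into questions about one class in the $K$-theory of $\Z_p$, where Galois cohomology is available. We use this to replace the quadratic bound on $p$ by a linear one.

\begin{thmC}
If $p>2n$, then $I\simeq\Sigma^{n^2-n}S\langle\det\rangle$.
\end{thmC}

\subsection*{Outline of proof}
We do not compute any differentials. Instead we let the height tend to infinity.

Lurie's theorem attaches even periodic ring spectra to versal families of one-dimensional $p$-divisible groups $G$ of height $N$. Over these rings we define a dualizing module $\cI$, which specializes to $IE_N$, and a sphere $S^G$. The Kodaira--Spencer isomorphism shows that $Q_N=\cI\otimes S^G$ is trivial on homotopy groups. The remaining obstructions to its triviality lie in the groups $H^{2j+1}(\omega^j)$ of the moduli of $p$-divisible groups.

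Adding an \'etale summand of height $m$ to $G$ changes $\cI$ and $S^G$ by mutually inverse spheres. So $Q_{N+m}$ restricts to $Q_N$, and does so $\GL_m(\Z_p)$-equivariantly. On the other hand, for large $N$ the moduli stack has, in a range of degrees, the cohomology of the product of the moduli of formal groups with $B\GL(\Z_p)^+$. The equivariance lets us cancel the second factor. Each obstruction then comes from the $(-1)$-stem of the Adams--Novikov $E_2$-page of the sphere, which is zero.

Several ingredients come from earlier work. The interpretation of $\pi_*IE_n$ through residues and top-degree forms is due to Hopkins and Gross. Devalapurkar \cite{Dev} treated $I$ as a dualizing sheaf in spectral algebraic geometry. Our $K$-theory class is close in spirit to the reduced norm of Hesselholt, Larsen and Lindenstrauss \cite{HLL}. A non-Noetherian extension of Lurie's construction, for another class of rings, is developed in \cite{BMR}.

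\section{Background}

We fix $p$ and work $p$-locally. We write $\Sph_A$ for the spherical Witt vectors of a perfect $\F_p$-algebra $A$, and $\Sph_p=\Sph_{\F_p}$. All limits are derived. Limits over categories of rings are taken after bounding cardinalities by a suitable strong limit cardinal.

\subsection{Lubin--Tate spectra and descent}\label{sec:descent}
Let $E^q$ be the $(q+1)$-fold $K(n)$-local tensor power of $E_n$. By \cite{DH},
\[
\pi_0E^q/p\cong A_q[\![u_1,\dots,u_{n-1}]\!],\qquad A_q=C(\G_n^q,k).
\]
The simplicial scheme $\Spec A_\bullet$ is the \v Cech nerve of $\Spec k\to\cM_n$, where $\cM_n$ is the stack of formal groups of height exactly $n$.

By an \emph{$E_n$-module with continuous $\G_n$-action} we mean a cartesian $K(n)$-local module over $E^\bullet$. Totalization identifies these with $K(n)$-local spectra, and their Tot-towers are pro-constant \cite[Prop.~10.10]{Mat}. We also use that $I$ is invertible, and that $L_nV$ has finite homotopy groups if $V$ is finite of type $n$ \cite{HS}.

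\subsection{Families of $p$-divisible groups}
Let $\cB_N$ be the stack over $\F_p$ of one-dimensional $p$-divisible groups of height $N$, and $\cM$ the stack over $\F_p$ of one-dimensional formal groups. Formal completion is a map $\pi\colon\cB_N\to\cM$. We write $\omega$ for the line bundle of invariant differentials.

A \emph{$p$-basis} of an $\F_p$-algebra $R$ is a finite tuple $x$ such that $R$, as a module over itself through Frobenius, is free on the monomials in $x$ with all exponents less than $p$. The cotangent complex of $R$ over $\F_p$ is then free on the $dx_i$.

\begin{defn}
A \emph{versal pair} of height $N$ is an $\F_p$-algebra $R$ admitting a $p$-basis, together with $G\in\cB_N(R)$, such that $\omega_G$ is free and the Kodaira--Spencer map $\omega_G\otimes\omega_{G^\vee}\to\Omega^1_R$ is an isomorphism. A morphism is a ring map $f$ with an isomorphism $f^*G\cong G'$. The category of versal pairs is $\cV_N$.
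\end{defn}

The basic example is the universal deformation of $\Gamma_N$ over $U=\F_p[\![u_1,\dots,u_{N-1}]\!]$. Call an $E_\infty$-ring \emph{admissible} if it is $p$-complete and even periodic, with torsion-free homotopy groups. The following form of Lurie's theorem is deduced from \cite{Lur} in Appendix~\ref{app}.

\begin{prop}\label{prop:versal}\leavevmode
\begin{enumerate}
\item The fiber product over $\cB_N$ of two versal pairs is affine and versal. It is their coproduct in $\cV_N$.
\item The map $\Spec U\to\cB_N$ is affine and faithfully flat, and $\Spec U\to\cM$ is flat.
\item There is a functor $\cO$ from $\cV_N$ to admissible rings with an oriented $p$-divisible group, whose reduction to $\pi_0\cO(R)/p$ is $(R,G)$. If $B$ is an admissible ring with an oriented $p$-divisible group whose reduction to $\pi_0B/p$ is versal, then $B\simeq\cO(\pi_0B/p)$ naturally.
\end{enumerate}
\end{prop}

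\subsection{The $K$-theory of $\Z_p$}
Put $\bK=\tau_{\ge1}K(\Z_p)^\wedge_p$ and $X=\Omega^\infty\bK$. The homotopy groups of $\bK$ are finitely generated over $\Z_p$. Let $B_m$ be the groupoid of free $\Z_p$-modules of rank $m$, that is, the classifying space of the \emph{discrete} group $\GL_m(\Z_p)$. We denote the standard map $B_m\to X$ by $\Lambda\mapsto\kappa(\Lambda)=[\Lambda]-m$.

\begin{prop}\label{prop:GL}
Fix $s$ and a finite-dimensional vector space $W$ over $\bar\F_p$. The following hold for all sufficiently large $m$.
\begin{enumerate}
\item The maps $H^a(X;\F_p)\to H^a(B_m;\F_p)\leftarrow H^a_{cts}(\GL_m(\Z_p);\F_p)$ are isomorphisms for $a\le s$.
\item $H^a_{cts}\big(\GL_m(\Z_p);\bigwedge^b\Hom(\F_p^m,W)\big)=0$ for $a\le s$ and $0<b\le s$.
\end{enumerate}
\end{prop}

\begin{proof}
Continuous cohomology is the colimit of the cohomology of the groups $\GL_m(\Z/p^r)$. Homological stability with constant or polynomial coefficients holds in a range that is the same for all local rings \cite{vdK}. So we may work stably.

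For (1), the groups $K_i(\Z/p^r)$ are finite for $i>0$, and $K(\Z_p)^\wedge_p\simeq\lim_rK(\Z/p^r)^\wedge_p$ \cite{HM}. Induction on Postnikov sections gives $H^*(X;\F_p)\cong\colim_rH^*(\GL(\Z/p^r);\F_p)$.

Part (2) is dual to Betley's theorem \cite[Thm.~4.2]{Bet}: for a commutative ring $R$ and a functor $T$ of finite degree with $T(0)=0$, one has $H_*(\GL(R);T(R^\infty))=0$.
\end{proof}

For $\Lambda\in B_m$, let $T=B\Lambda$ be the associated $p$-complete torus, and let
\[
S^\Lambda=(\Sph_p[T])^{hT}
\]
be its stable top cell. This is a $p$-complete $m$-sphere with top homology $\det\Lambda$. The construction takes sums to tensor products, so it defines a map of spectra $J\colon K(\Z_p)\to\pic(\Sph_p)$, which is the identity on $\pi_1$. It is the negative of the map $J_{\Z_p}$ of \cite{ClJ}. Write
\[
\tau_{\ge1}\pic(\Sph_p)=\Sigma\F_p^\times\times\mathbf b
\]
with $\mathbf b$ a $p$-complete spectrum. On connected covers the first component of $J$ is the determinant modulo $p$, and the second is a map $J\colon\bK\to\mathbf b$.

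\subsection{\'Etale spheres}\label{sec:etale}
For a presheaf of spectra $\cF$ on an affine \'etale site, let $\cF^\sharp$ be the limit over $j$ of the sheafifications of $\tau_{\le j}(\cF/p^j)$. This functor is exact, and it inverts maps that are equivalences on stalks modulo $p$. We apply it in particular to constant presheaves, and write $\underline X(R)=\Omega^\infty\bK^\sharp(R)$.

\begin{defn}
An \emph{\'etale sphere} of dimension $d$ over an $\F_p$-algebra $R$ is an \'etale $\F_p^\times$-torsor together with a point of $\Omega^\infty\mathbf b^\sharp(R)$, regarded as a twisted form of $\Sigma^d\Sph_p$. Its image under $\tau_{\le1}$ is a rank one $\Z_p$-local system, its \emph{orientation}.
\end{defn}

These notions are unchanged by perfection, and by passage from $A[\![u]\!]$ to $A$, because the same is true of finite \'etale covers and of \'etale cohomology with $\F_p$-coefficients. They extend to stacks by descent. An \'etale sphere over $\cM_n$ is a $p$-adic sphere with a continuous action of $\bar\G_n=\Aut(\bar\F_p,\Gamma)$.

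Let $B$ be admissible. \'Etale $\pi_0B/p$-algebras lift uniquely to $p$-completely \'etale $B$-algebras $B'$. The presheaves $\pi_tB'$ and $1+p\pi_0B'$ have complete filtrations with quasi-coherent quotients, so they are acyclic sheaves. Hence $\tau_{[2,s]}\pic(B')$ is a $p$-complete sheaf of spectra. For the same reason, the delooping of the units of $B'$ congruent to $1$ modulo $p$ is a limit of truncated $p$-complete sheaves, and so receives a map from $\mathbf b^\sharp$. Together with \'etale descent for the torsor, this turns an \'etale sphere $S^V$ over $\pi_0B/p$ into an invertible $B$-module $B\otimes S^V$, naturally in $B$. If $S^V$ has dimension $d$ and orientation $\LL$, then $\pi_d(B\otimes S^V)=\LL\otimes\pi_0B$. For $S^V$ over $\cM_n$ we define
\[
S\langle V\rangle=\Tot(E^\bullet\otimes S^V).
\]

Finally, a section $\xi\in\underline X(R)$ can be used as if it were a point of $X$. Precisely, for every bounded above $p$-complete \'etale sheaf of spectra $\cF$ there is an evaluation map
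\begin{equation}\label{eq:ev}
\ev_\xi\colon\cF(R)^X\longrightarrow\cF(R).
\end{equation}
To construct it we may replace $\cF$ by $\cF/p^i$. Let $X_j=\Omega^\infty\tau_{\le j}(\bK/p^j)$. The map $H_*(X;\F_p)\to\{H_*(X_j;\F_p)\}_j$ is a pro-isomorphism in each degree, so $\cF(R)^X=\colim_j\cF(R)^{X_j}$. Now $\cF(R)^{X_j}$ is the spectrum of maps from the constant sheaf $X_j$ to $\cF$, and $\xi$ provides compatible sections of these constant sheaves. The map $\ev_\xi$ is natural in $R$, $\xi$ and $\cF$. It is left inverse to the inclusion of constant maps, and it is ordinary evaluation when $\xi$ is constant. The same construction applies to $X\times X$.

\section{The sphere of a $p$-divisible group}

In this section $A$ ranges over perfect $\F_p$-algebras, and $\varphi$ is the Frobenius. Let $\cT=K(W(-))^\sharp$.

\begin{lem}\label{lem:T}
There are natural equivalences of \'etale sheaves $\cT^{h\varphi}\simeq\TC(\Z_p)^\sharp$ and $K(-)^\sharp\simeq\Z_p^\sharp$. In particular, the rank zero part of $\Omega^\infty\cT^{h\varphi}$ is $\underline X$.
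\end{lem}

\begin{proof}
We use two results from \cite{CMM}: the functor $\TC/p$ commutes with filtered colimits of rings, and the trace $K/p\to\TC/p$ is an equivalence on strictly henselian local rings of residue characteristic $p$. Since $\TC/p$ is also insensitive to $p$-completion, the stalk of $\cT/p$ at a strictly henselian perfect ring $A$ is $\TC(W(A))/p$.

For such $A$, the map $1-\varphi$ is surjective on $A$ with kernel $\F_p$, so $\Sph_A^{h\varphi}=\Sph_p$. After $p$-completion we have $\THH(W(A))=\THH(\Z)\otimes\Sph_A$. Thus $\THH(\Z_p)\to\THH(W(A))^{h\varphi}$ is a $p$-adic equivalence of cyclotomic spectra, and applying $\TC$ gives the first claim. The second follows from $\TC(A)/p=\F_p$. The last follows from $K(\Z_p)^\wedge_p=\tau_{\ge0}\TC(\Z_p)^\wedge_p$ \cite{HM}.
\end{proof}

Let $G$ be a $p$-divisible group over $A$ of height $N$ and dimension $d\in\{0,1\}$, with contravariant Dieudonn\'e module $M$. There is an exact sequence
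\[
0\to\varphi^*M\xrightarrow{F}M\to L\to0,
\]
in which $L$ is a projective $A$-module of rank $d$. It gives a path $[M]\simeq\varphi[M]+i_*[L]$, where $i_*\colon K(A)\to K(W(A))$ is the transfer.

If $d=0$, the last term vanishes. If $d=1$, Lemma~\ref{lem:T} gives a contractible space of paths $[L]\simeq[A]$ in $K(-)^\sharp$, and the resolution $W(A)\xrightarrow{p}W(A)$ of $A$ gives a path $i_*[A]\simeq0$. In both cases we obtain a natural path $[M]\simeq\varphi[M]$ in $\cT(A)$, and therefore a section
\[
\kappa(G)=[M]-N\in\underline X(A).
\]

The determinant of this path is the isomorphism $p^{-d}\det F\colon\varphi^*\det M\to\det M$. Its fixed points form a rank one $\Z_p$-local system $\LL_G$ with $\LL_G\otimes W(A)=\det M$. So the image of $\kappa(G)$ under $\tau_{\le1}$ is the pro-$p$ part of $\LL_G$. Over an arbitrary $\F_p$-algebra we define $\kappa(G)$ and $\LL_G$ by passing to the perfection.

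\begin{defn}
The sphere $S^G$ is the \'etale sphere of dimension $N$ given by the torsor $\LL_G/p$ and the section $J\kappa(G)$. Its inverse is denoted by $S^{-G}$.
\end{defn}

For a $\Z_p$-local system $\Lambda$, let $\Lambda^*=\Hom(\Lambda,\Q_p/\Z_p)$. This \'etale $p$-divisible group has Dieudonn\'e module $\Lambda\otimes W(A)$, with $F=1\otimes\varphi$. The next statement is therefore immediate from the construction.

\begin{prop}\label{prop:additive}
The orientation of $S^G$ is $\LL_G$. Naturally in $G$ and $\Lambda\in B_m$,
\[
\kappa(G\oplus\Lambda^*)\simeq\kappa(G)+\kappa(\Lambda),\qquad S^{G\oplus\Lambda^*}\simeq S^G\otimes S^\Lambda .
\]
\end{prop}

\begin{rem}\label{rem:cts}
For a local system $\Lambda$ we may thus write $\kappa(\Lambda)=\kappa(\Lambda^*)$ and $S^\Lambda=S^{\Lambda^*}$. Up to equivalence, this is the only way to make the actions of the groups $\GL_m(\Z_p)$ on the top cells continuous, compatibly with stabilization in $m$. Indeed, two choices agree in each $\tau_{\le j}(\mathbf b/p^j)$ by Proposition~\ref{prop:GL}(1). There is no $\lim^1$ term, because $\GL_m(\Z_p)$ has finite continuous cohomology groups with finite coefficients.
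\end{rem}

\section{The dualizing module of a family}

\subsection{Lubin--Tate pairs}
To define a dual we need a closed subscheme along which to take local cohomology.

\begin{defn}
A \emph{Lubin--Tate pair} is a versal pair $(R,G)$ with a topology on $R$ of the following form. There is an isomorphism $R\cong A[\![u]\!]=A[\![u_1,\dots,u_{N-1}]\!]$, where $A$ is perfect and complete for a finitely generated ideal $\mathfrak i$, and the topology is $(\mathfrak i,u)$-adic. These pairs and their continuous morphisms form a category $\cL_N$.
\end{defn}

The subring $A=\bigcap_jR^{p^j}$ is intrinsic. For a morphism $R\to R'$, the images of the $u_i$ have topologically nilpotent constant terms, and their Jacobian is invertible by versality. So they are coordinates on $R'$:
\begin{equation}\label{eq:coords}
R'=A'[\![u]\!].
\end{equation}
For a functor $\cF$ on $\cL_N$, we write $\cF(\cL_N)$ for its limit.

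\begin{prop}\label{prop:site}
Restriction is an equivalence $R\Gamma(\cB_N;\omega^j)\simeq(\pi_{2j}\cO/p)(\cL_N)$. Moreover, $H^0(\cL_N;\pi_0\cO)=\Z_p$.
\end{prop}

\begin{proof}
We first show that the limit of $\omega^j$ over $\cV_N$ is $R\Gamma(\cB_N;\omega^j)$. Let $U^q$ be the coproduct of $q+1$ copies of $U$. By Proposition~\ref{prop:versal} and flat descent, $\omega^j(R)=\Tot\omega^j(R\sqcup U^\bullet)$. The functor $R\mapsto\omega^j(R\sqcup U^q)$ is right Kan extended from the category of objects under $U^q$, so its limit is $\omega^j(U^q)$. The limit of $\omega^j$ is therefore $\Tot\omega^j(U^\bullet)=R\Gamma(\cB_N;\omega^j)$.

Next we show that $\omega^j$ on $\cV_N$ is right Kan extended from $\cL_N$. Let $R$ be versal with $p$-basis $x$. Take tuples $t_0,\dots,t_q$ of $N-1$ variables each, and let $R^q$ be the completion of
\[
R[t_0^{1/p^\infty},\dots,t_q^{1/p^\infty}]
\]
at $(t_0-x,\dots,t_q-x)$. The tuple $u=x-t_0$ is a $p$-basis before completion, and hence after it. A ring that is complete along a $p$-basis $u$ has the form $A[\![u]\!]$ with $A$ perfect, as one sees by iterating the definition of a $p$-basis. The elements $t_a-t_0$ lie in $A$. Thus $R^q$ is a Lubin--Tate pair.

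Let $R'=A'[\![u']\!]$ be any Lubin--Tate pair under $R$. A morphism $R^0\to R'$ under $R$ is a tuple $t$ in $A'$ such that $t-x$ is topologically nilpotent. The constant terms of $x$ give such a tuple. So, among Lubin--Tate pairs under $R$, the object $R^0$ maps to every object, and $R^q$ is its $(q+1)$-fold coproduct. The value of the Kan extension at $R$ is therefore $\Tot\omega^j(R^\bullet)$. Now $R^\bullet$ is the inverse limit over $r$ of the Amitsur complexes of the faithfully flat $R$-algebras $R[t^{1/p^\infty}]/((t_i-x_i)^r)_i$. Hence $\Tot\omega^j(R^\bullet)=\omega^j(R)$, as required.

A function on $\cB_N$ is determined by its value at a geometric generic point of $\Spec U$. There the group is isomorphic to $\mu_{p^\infty}\oplus(\Q_p/\Z_p)^{N-1}$, which is defined over $\F_p$. So the function is a constant in $\F_p$. The last claim follows because $\pi_0\cO$ is $p$-complete and torsion-free.
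\end{proof}

\subsection{The dualizing module}
Let $R=A[\![u]\!]$ be a Lubin--Tate pair. The inclusion of $A$ lifts uniquely to a map $\Sph_A\to\cO(R)$, and $\tilde R=\pi_0\cO(R)$ is isomorphic to $W(A)[\![u]\!]$. Let $\fb\subset W(A)$ be generated by $p$ and lifts of generators of $\mathfrak i$, and put $\fa=(\fb,u)\subset\tilde R$. Writing $\Gamma_\fa$ for local cohomology, define the $\cO(R)$-module
\[
\cI(R)=F_{\Sph_A}\big(\Gamma_\fa\cO(R),\ \Sph_A\otimes I_{\Q/\Z}\big).
\]
For $R=\pi_0E_n/p$ we have $\Gamma_\fa E_n=M_nE_n$, and the trace $\Sph_k\to\Sph_p$ identifies $\cI(R)$ with $IE_n$.

Both arguments of $F_{\Sph_A}$ may be replaced by their $\fb$-completions, and after this completion $\Gamma_\fa$ agrees with $\Gamma_{(u)}$. Given $R\to R'$, the universal property of local cohomology, applied in complete modules, gives a canonical map
\[
\big(\Gamma_\fa\cO(R)\otimes_{\Sph_A}\Sph_{A'}\big)^\wedge_{\fb'}\longrightarrow\big(\Gamma_{\fa'}\cO(R')\big)^\wedge_{\fb'}.
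\]
It is an equivalence by \eqref{eq:coords}. Base change along $\Sph_A\to\Sph_{A'}$ therefore makes $\cI$ a functor on $\cL_N$.

\begin{prop}\label{prop:algebraic}
Let $Q_N(R)=\cI(R)\otimes S^G$. There is a natural isomorphism of $\pi_*\cO$-modules $\pi_*Q_N\cong\pi_*\cO$ on $\cL_N$. In particular, $Q_N$ is invertible and compatible with base change.
\end{prop}

\begin{proof}
The $\Sph_p$-module $\Z_p$ is of finite type, $\Sph_A$ is flat over $\Sph_p$, and $I_{\Q/\Z}$ is bounded above. Hence
\[
F_{\Sph_A}(W(A),\Sph_A\otimes I_{\Q/\Z})\simeq\Sph_A\otimes_{\Sph_p}F_{\Sph_p}(\Z_p,I_{\Q/\Z})\simeq W(A)\otimes\Q_p/\Z_p .
\]
If $Y$ is an $\Sph_A$-module whose homotopy groups are free over $W(A)$, its Postnikov filtration now gives
\[
\pi_jF_{\Sph_A}(Y,\Sph_A\otimes I_{\Q/\Z})^\wedge_p=\Hom_{W(A)}(\pi_{1-j}Y,W(A)).
\]
These groups are products of copies of $W(A)$, so they are already $\fb$-complete. Take $Y=\Gamma_{(u)}\cO(R)$. The residue pairing gives
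\begin{equation}\label{eq:residue}
\pi_j\cI(R)=\Hom_{W(A)}\big(H^{N-1}_{(u)}(\pi_{N-j}\cO(R)),W(A)\big)\cong\Omega^{N-1}_{\tilde R}\otimes\pi_{j-N}\cO(R),
\end{equation}
where the differentials are continuous and relative to $W(A)$. Modulo each open ideal of $W(A)$, the residue is independent of the coordinates. So \eqref{eq:residue} is independent of them, and it is natural by \eqref{eq:coords}.

Let $\DD$ be the value on $\tilde R$ of the Dieudonn\'e crystal of $G$ \cite{BBM}. The lift $\tilde G$ of $G$ gives the Hodge sequence $0\to\omega_{\tilde G}\to\DD\to\Lie\tilde G^\vee\to0$ and the Kodaira--Spencer map $\omega_{\tilde G}\otimes\omega_{\tilde G^\vee}\to\Omega^1_{\tilde R}$. The latter is an isomorphism, since it is one modulo $p$. Taking determinants,
\[
\Omega^{N-1}_{\tilde R}\cong\omega_{\tilde G}^{N}\otimes(\det\DD)^{-1}.
\]
As $\omega_{\tilde G}=\pi_2\cO(R)$, we obtain $\pi_{-N}\cI(R)\cong(\det\DD)^{-1}$.

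The operator $p^{-1}\det F$ makes $\det\DD$ a unit-root $F$-crystal. Over a ring with a $p$-basis, such a crystal is canonically associated with its local system of fixed points \cite[\S2.4]{BM}. This local system can be computed on the perfection, where it is $\LL_G$. Thus $\det\DD\cong\LL_G\otimes\tilde R=\pi_N(\cO(R)\otimes S^G)$, and $\pi_0Q_N(R)\cong\tilde R$ naturally.
\end{proof}

\subsection{Raising the height}
The next result is the reason for the definition of $S^G$.

\begin{prop}\label{prop:raise}
There is a functor $\cL_N\times B_m\to\cL_{N+m}$, written $((R,G),\Lambda)\mapsto(R_\Lambda,G_\Lambda)$, and a natural ring map $\cO(R_\Lambda)\to\cO(R)$, with the following properties. Both hold naturally in $(R,G)$ and $\Lambda$.
\begin{enumerate}
\item The restriction of $G_\Lambda$ along $R_\Lambda\to R$ is $G\oplus\Lambda^*$.
\item $Q_{N+m}(R_\Lambda)\otimes_{\cO(R_\Lambda)}\cO(R)\simeq Q_N(R)$.
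\end{enumerate}
\end{prop}

\begin{proof}
Let $E=\cO(R)$, with its oriented $p$-divisible group $\mathbf G$. Put $T=B\Lambda$ and $E'=E^{BT}$. The base point of $BT$ gives a map $E'\to E$. Define $R_\Lambda=\pi_0E'/p\cong R[\![y_1,\dots,y_m]\!]$, with the $(\mathfrak i,u,y)$-adic topology.

The orientation identifies $\Spf E'$ with $\Lambda\otimes\mathbf G^\circ$. For lattices over $\Z$ this is \cite[Prop.~4.3.23]{Lur}. The identification is natural for $\Z_p$-linear maps as well: on truncated test rings with $p$ nilpotent, $\mathbf G^\circ$ takes values in $p$-power torsion $\Z$-modules, and these have a unique $\Z_p$-module structure.

Over $\Spf E'$ we thus have a tautological map $\Lambda^\vee\to\mathbf G^\circ$. Push out the extension $\Lambda^\vee\to\Lambda^\vee[1/p]\to\Lambda^*$ along it to obtain
\[
0\to\mathbf G\to\mathbf G_\Lambda\to\Lambda^*\to0 .
\]
This $p$-divisible group algebraizes over $E'$ \cite[Thm.~3.2.2]{Lur}. Its identity component is $\mathbf G^\circ$, so it is oriented. Let $G_\Lambda$ be its reduction to $R_\Lambda$. Then (1) holds.

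As in Serre--Tate theory, an infinitesimal deformation of $G\oplus\Lambda^*$ is a deformation $G'$ of $G$ together with a point of $\Lambda\otimes\hat G'$ that reduces to zero. Hence the Kodaira--Spencer map of $G_\Lambda$ is an isomorphism modulo $(y)$, and so it is an isomorphism. Therefore $(R_\Lambda,G_\Lambda)$ is a Lubin--Tate pair, and $\cO(R_\Lambda)\simeq E'$ by Proposition~\ref{prop:versal}(3).

We turn to (2). The $E'$-module $E=E'/(y_1,\dots,y_m)$ is perfect, and $E\otimes_{E'}\Gamma_{(\fa,y)}E'=\Gamma_\fa E$. By adjunction,
\[
\cI(R)\simeq F_{E'}(E,\cI(R_\Lambda))\simeq F_{E'}(E,E')\otimes_{E'}\cI(R_\Lambda).
\]
Let $C=F(T_+,\Sph_p)$, with $T$ acting by translation. The functor $(E\otimes_{\Sph_p}-)^{hT}$ takes $\Sph_p$ to $E'$ and $C$ to $E$. It induces a map $S^\Lambda=F(C,\Sph_p)^{hT}\to F_{E'}(E,E')$, and hence a natural $E$-linear map
\[
E\otimes_{\Sph_p}S^\Lambda\longrightarrow F_{E'}(E,E').
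\]
To see that it is an equivalence, we reduce by the K\"unneth formula to $m=1$. Then $\Sigma C\simeq\Sph_p[T]$, and the generator of $S^\Lambda$ is the collapse $T_+\to S^0$, whose cofiber is the representation sphere $S^{\mathbb C}$. Our functor turns this into the cofiber sequence $\Sigma E\to E'\xrightarrow{y}\Sigma^2E'$. Its first map generates $\pi_*F_{E'}(E,E')$, as required.

We conclude that $\cI(R_\Lambda)\otimes_{E'}E\simeq\cI(R)\otimes S^{-\Lambda}$. By (1) and Proposition~\ref{prop:additive}, the sphere $S^{G_\Lambda}$ restricts to $S^G\otimes S^\Lambda$. The factors $S^{\pm\Lambda}$ cancel.
\end{proof}

\section{The stable cohomology of the moduli of $p$-divisible groups}

For $j\ge0$, let $C_j$ be the $p$-completed normalized cobar complex of $(MU_*,MU_*MU)$ in internal degree $2j$. It computes the $p$-completed cohomology of $\omega^j$ on the moduli of formal groups. It is a complex of finite free $\Z_p$-modules concentrated in degrees $0,\dots,j$. In particular,
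\begin{equation}\label{eq:stem}
H^{2j+1}(C_j)=0 .
\end{equation}
The formal group of an admissible ring $B$ gives a natural map $C_j\to\pi_{2j}B$. Composing with \eqref{eq:ev} for the sections $\kappa(G)$, we obtain
\[
\theta_N\colon C_j^X\longrightarrow(\pi_{2j}\cO)(\cL_N)^X\xrightarrow{\ \ev_\kappa\ }(\pi_{2j}\cO)(\cL_N).
\]

\begin{thm}\label{thm:stable}
Fix $s$. For all sufficiently large $N$, the map $\theta_N$ is an isomorphism on cohomology in degrees at most $s$.
\end{thm}

Evaluation at $\kappa(G)$ makes sense for the structure sheaf of any $\F_p$-algebra over $\cB_N$. It gives a map of complexes of sheaves on $\cM$,
\[
\alpha_N\colon C^*(X;\F_p)\otimes O_\cM\longrightarrow R\pi_*O_{\cB_N},
\]
where $O$ denotes the ordinary structure sheaf. By Proposition~\ref{prop:versal}(2), the \v Cech complex of $\Spec U\to\cB_N$ represents the target by flat quasi-coherent sheaves in non-negative degrees, compatibly with base change. We begin with the fibers of $\alpha_N$.

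\begin{lem}\label{lem:fiber}
Fix $h\ge1$ and $s$. For all sufficiently large $N$, the fiber of $\alpha_N$ at $\Gamma_h\in\cM(\bar\F_p)$ is an isomorphism on cohomology in degrees at most $s$.
\end{lem}

\begin{proof}
Put $m=N-h$ and $\Lambda=\Z_p^m$. A $p$-divisible group of height $N$ whose formal group is $\Gamma_h$ is an extension of an \'etale group of height $m$ by $\Gamma_h$ \cite[II.4.9]{Mes}. Locally in the fpqc topology it is $\Gamma_h\oplus\Lambda^*$. So the fiber of $\pi$ is the classifying stack of the affine group scheme
\[
H=(\Lambda\otimes T_p\Gamma_h)\rtimes\GL_m(\Z_p),\qquad T_p\Gamma_h=\lim_r\Gamma_h[p^r].
\]
For $h>1$, representations of $T_p\Gamma_h$ are the torsion modules over the coordinate ring of the dual formal group $\Gamma_h^\vee$, which is a power series ring. For $h=1$, the group $T_p\Gamma_h$ is of multiplicative type and $\Lie\Gamma_h^\vee=0$. In either case
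\[
H^b(\Lambda\otimes T_p\Gamma_h;\bar\F_p)=\textstyle\bigwedge^b\Hom(\Lambda/p,\Lie\Gamma_h^\vee).
\]
By Proposition~\ref{prop:GL}(2) and the Hochschild--Serre spectral sequence, restriction from $H$ to the profinite group $\GL_m(\Z_p)$ is an isomorphism in degrees at most $s$ for large $m$. By Proposition~\ref{prop:GL}(1), so is further restriction to $B_m$.

On $B_m$ the section $\kappa$ is $\Lambda\mapsto\kappa(\Gamma_h)+\kappa(\Lambda)$. The first term is a point of the connected space $\underline X(\bar\F_p)=X$. Thus the composite $H^*(X;\bar\F_p)\to H^*(H;\bar\F_p)\to H^*(B_m;\bar\F_p)$ is the standard map. It too is an isomorphism in this range, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Both sides are $p$-complete, so it suffices to prove the statement modulo $p$, for every $s$. By Proposition~\ref{prop:site}, the map $\theta_N/p$ is $R\Gamma(\cM;\alpha_N\otimes\omega^j)$. It is therefore enough to show that, for fixed $r$ and large $N$, the cone of $\alpha_N$ lies in $D^{\ge r-1}$.

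Pull the cone back along the faithfully flat map $\Spec\F_p[v_1,v_2,\dots]\to\cM$, and let $Z_h$ be its derived quotient by $(v_1,\dots,v_{h-1})$. Flatness of the \v Cech complex gives $Z_{r+1}\in D^{\ge-1}$. A formal group of height exactly $h$ is fpqc locally isomorphic to $\Gamma_h$. So Lemma~\ref{lem:fiber} shows that, for large $N$, we have $Z_h[v_h^{-1}]\in D^{\ge r}$ for $1\le h\le r$. Consider the fiber sequences
\[
\colim_i\Sigma^{-1}Z_h/v_h^i\longrightarrow Z_h\longrightarrow Z_h[v_h^{-1}].
\]
Each $Z_h/v_h^i$ is an iterated extension of copies of $Z_{h+1}$. Descending induction on $h$ gives $Z_h\in D^{\ge r-h}$. The case $h=1$ is the claim.
\end{proof}

\section{The Gross--Hopkins duals of $E_n$ and of the sphere}

\subsection{The obstructions vanish}
By Proposition~\ref{prop:algebraic}, the module $Q_N$ lifts to a class
\[
q_N\in\pi_0(\tau_{\ge2}\pic\,\cO)(\cL_N).
\]
Let $\cF$ be one of the functors $\tau_{\ge2}\pic\,\cO$, $\tau_{[2,s]}\pic\,\cO$ or $\Sigma^s\pi_{s-1}\cO$. Proposition~\ref{prop:raise} gives a restriction map
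\[
\mu^*\colon\cF(\cL_{N+m})\longrightarrow\cF(\cL_N)^{B_m}.
\]

\begin{lem}\label{lem:constant}
The class $\mu^*q_{N+m}$ is the constant family with value $q_N$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:raise}(2), the two classes agree in $\pi_0$ of the limit of $\pic\,\cO$ over $\cL_N\times B_m$. Their difference therefore comes from $\pi_1$ of the limit of $\tau_{\le1}\pic\,\cO$. That group is $H^0(\cL_N;\pi_0\cO)^\times=\Z_p^\times$ by Proposition~\ref{prop:site}. Its elements lift to $\pi_1\pic(\Sph_p)$, so the connecting map is zero.
\end{proof}

\begin{prop}\label{prop:rigid}
For all $N$ and $s$, the image of $q_N$ in $\pi_0(\tau_{[2,s]}\pic\,\cO)(\cL_N)$ is zero.
\end{prop}

\begin{proof}
We use induction on $s$, for all $N$ at once. There is nothing to prove for $s=1$. Since $\cO$ is even, only the steps with $s=2j+1$ need an argument.

Fix $N$, and let $\cF$ be $\tau_{[2,s]}\pic\,\cO$ or $\Sigma^s\pi_{2j}\cO$. The spectrum $\cF(\cL_N)$ is $p$-complete and $s$-truncated. For large $m$, Proposition~\ref{prop:GL}(1) therefore lets us define
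\[
\epsilon\colon\pi_0\cF(\cL_{N+m})\xrightarrow{\mu^*}\pi_0\cF(\cL_N)^{B_m}\xleftarrow{\ \cong\ }\pi_0\cF(\cL_N)^X\xrightarrow{\ \ev_{-\kappa}\ }\pi_0\cF(\cL_N).
\]
This map is natural in $\cF$, and it takes $q_{N+m}$ to $q_N$ by Lemma~\ref{lem:constant}. By the inductive hypothesis, the image of $q_{N+m}$ lifts to $\pi_0(\Sigma^s\pi_{2j}\cO)(\cL_{N+m})$. So it suffices to show that $\epsilon=0$ for $\cF=\Sigma^s\pi_{2j}\cO$ and large $m$.

By Theorem~\ref{thm:stable}, every class in the source is $\theta_{N+m}(c)$ for some map $c\colon X\to\Omega^\infty\Sigma^sC_j$. Write this class as $G\mapsto c(\kappa(G))$. The formal group of $\cO(R_\Lambda)$ restricts to that of $\cO(R)$, and $\kappa(G_\Lambda)$ restricts to $\kappa(G)+\kappa(\Lambda)$. Hence $\mu^*\theta_{N+m}(c)$ is the family
\[
(G,\Lambda)\longmapsto c\big(\kappa(G)+\kappa(\Lambda)\big).
\]
Its extension from $B_m$ to $X$ is $(G,x)\mapsto c(\kappa(G)+x)$. Evaluating at $x=-\kappa(G)$ gives the image of $c(0)\in H^{2j+1}(C_j)$. This is zero by \eqref{eq:stem}.
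\end{proof}

\subsection{The dual of $E_n$}
Let $R_q=\pi_0E^q/p=A_q[\![u]\!]$, with the $u$-adic topology. Each $E^q$ carries its oriented Quillen $p$-divisible group \cite[\S4.6]{Lur}, which is pulled back from $E_n$ and so has versal reduction. Thus $R_\bullet$ is a cosimplicial object of $\cL_n$, and $\cO(R_\bullet)\simeq E^\bullet$ by Proposition~\ref{prop:versal}(3). The cartesian module $\cI(R_\bullet)$ is $IE_n$ with its continuous $\G_n$-action.

\begin{thm}\label{thm:E}
For every $p$ and $n$, there is an equivalence $IE_n\simeq E_n\otimes S^{-\Gamma}$ of $E_n$-modules with continuous $\G_n$-action.
\end{thm}

\begin{proof}
The group $G$ over $R_\bullet$ restricts to $\Gamma$ over $A_\bullet$. So we must trivialize the invertible $E^\bullet$-module $Q^\bullet=Q_n(R_\bullet)$.

Let $g\in\pi_0Q^0$ be the invariant generator of Proposition~\ref{prop:algebraic}. By Proposition~\ref{prop:rigid}, for every $s$ there is an equivalence of cosimplicial spectra $\tau_{[0,s]}E^\bullet\simeq\tau_{[0,s]}Q^\bullet$ carrying $1$ to $g$. So $g$ lifts to $\pi_0\Tot_s\tau_{[0,s]}Q^\bullet$. As $\Tot_s\tau_{>s}Q^\bullet$ is $1$-connective, it lifts to $\pi_0\Tot_sQ^\bullet$.

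The Tot-tower is pro-constant, so $g$ lifts to $\pi_0\Tot Q^\bullet$. The lift is a map of cosimplicial modules $E^\bullet\to Q^\bullet$ sending $1$ to a generator, and hence is an equivalence.
\end{proof}

\begin{cor}
For every finite subgroup $F\subset\G_n$, we have $I(E_n^{hF})\simeq E_n^{hF}\otimes S\langle-\Gamma\rangle$.
\end{cor}

\begin{proof}
Tate vanishing gives $I(E_n^{hF})\simeq(IE_n)^{hF}$; see \cite[\S2.2]{HLS}. By descent, $E_n\otimes S^{-\Gamma}\simeq E_n\otimes S\langle-\Gamma\rangle$ with $\G_n$ acting only on the first factor of the right side. The second factor is invertible, so it commutes with fixed points.
\end{proof}

\begin{rem}
The theorem explains why the shift $4+n$ of \cite{HLS} is linear in $n$. Let $p=2$. The central $C_2$ acts on the universal family over the strictly henselian ring $\bar\F_2[\![u]\!]$, so the $C_2$-spheres at its closed and generic points agree. This gives $S^{\Gamma_n}\simeq S^{\Gamma_1}\otimes S^{(n-1)\sigma}$, where $\sigma$ is the sign representation. Since $E_n$ is $(1+\sigma)$-periodic \cite{HaS}, we get $IE_n\simeq\Sigma^{n-1}E_n\otimes S^{-\Gamma_1}$ over $\bar\F_2$, with a twisting $C_2$-sphere that does not depend on $n$.
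\end{rem}

\subsection{The dual of the sphere}
The $K(n)$-local Spanier--Whitehead dual $DE_n$, with its continuous action, is the cosimplicial module
\[
D^q=F_{\Sph_{A_q}}\big(E^q,L_{K(n)}\Sph_{A_q}\big).
\]
Let $\fg=\End(\Gamma)$, a $\Z_p$-local system of rank $n^2$ on $\cM_n$.

\begin{thm}[Beaudry--Goerss--Hopkins--Stojanoska, Clausen]\label{thm:SW}
There is an equivalence $D^\bullet\simeq E^\bullet\otimes S^{-\fg}$.
\end{thm}

We explain how this is read off from the sources. By \cite{BGHS}, $DE_n$ is the twist of $E_n$ by the inverse of the dualizing sphere of $\G_n$. This inverse is $\lim_H\Sph_p^{hH}$, where $H$ runs over the open normal subgroups and the maps are transfers. The equivalence is the $E_n$-linear extension of the limit of the unit maps $\Sph_p^{hH}\to E_n^{hH}\simeq D(E_n^{hH})$; compare \cite[Prop.~16]{Str}. Each of these is equivariant for the finite group $\G_n/H$, so the equivalence respects the continuous actions. By \cite{ClLin}, the dualizing sphere with its continuous action is the top cell of the torus $B\fg$. This is our $S^\fg$, by Remark~\ref{rem:cts}.

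\begin{thm}\label{thm:I}
For every $p$ and $n$, there is an equivalence $I\simeq S\langle\fg-\Gamma\rangle$.
\end{thm}

\begin{proof}
Since $\Gamma_\fa E^q=E^q\otimes M_nS^0$, we have
\[
\cI(R_q)=F_{\Sph_{A_q}}\big(E^q,\ F(M_nS^0,\Sph_{A_q}\otimes I_{\Q/\Z})\big).
\]
We claim that $\Sph_{A_q}\otimes I\to F(M_nS^0,\Sph_{A_q}\otimes I_{\Q/\Z})$ is a $K(n)$-localization. The target is $K(n)$-local, and $\Sph_{A_q}$ is $p$-adically a sum of spheres. After tensoring with the dual of a finite complex $V$ of type $n$, the map on homotopy groups is
\[
\textstyle\bigoplus\Hom(\pi_*L_nV,\Q_p/\Z_p)\longrightarrow\Hom(\pi_*L_nV,\bigoplus\Q_p/\Z_p).
\]
This is an isomorphism, because $\pi_*L_nV$ is finite in each degree. The claim follows.

As $I$ is invertible, we obtain $\cI(R_\bullet)\simeq D^\bullet\otimes I$. Theorems~\ref{thm:E} and~\ref{thm:SW} now give $E^\bullet\otimes I\simeq E^\bullet\otimes S^{\fg}\otimes S^{-\Gamma}$. Take totalizations.
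\end{proof}

\section{The exotic part of the Gross--Hopkins dual}

We now evaluate the formula of Theorem~\ref{thm:I} in a range of primes.

\begin{thm}\label{thm:linear}
If $p>2n$, then $I\simeq\Sigma^{n^2-n}S\langle\det\rangle$.
\end{thm}

Assume $p>2n$ throughout this section, so that $p$ is odd and $n\le p-2$. The group $\bar\G_n=\Aut(\Gamma)\rtimes\hat\Z$ then has no $p$-torsion. By the theorems of Lazard and Serre, it has finite mod $p$ cohomology and $p$-cohomological dimension $n^2+1$. For a $p$-complete spectrum $Y$, write $Y^*(\cM_n)$ for the cohomology of $\cM_n$ with coefficients in $Y^\sharp$. This is the continuous $Y$-cohomology of $\bar\G_n$.

Let $\bK_1=L_{K(1)}\bK\simeq L_{K(1)}K(\Q_p)$, and consider the ring $\cA=\bK_1^0(\cM_n)$. Thomason's descent theorem \cite{Tho} identifies $\bK_1$ with the fixed points of $KU_p$ under the absolute Galois group of $\Q_p$, acting through the cyclotomic character. So there is a multiplicative spectral sequence
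\begin{equation}\label{eq:galois}
H^a\big(\Q_p;KU_p^b(\cM_n)\big)\Longrightarrow\bK_1^{a+b}(\cM_n),\qquad0\le a\le2 .
\end{equation}
The Adams operations for $\F_p^\times\subset\Z_p^\times$ split $\bK_1$, $\cA$ and \eqref{eq:galois} into \emph{weights} $w\in\Z/(p-1)$. In weight $w$, the coefficients are finite extensions of Tate twists $Y(i)$ of finitely generated trivial modules, with $i\equiv w$. Hence $H^0$ vanishes unless $w\equiv0$. By local Tate duality, $H^2$ vanishes unless $w\equiv1$.

Put $\LL=\LL_\Gamma$ and
\[
\xi=\kappa(\fg)-\kappa(\Gamma)+\kappa(\LL)\in\bK^0(\cM_n).
\]

\begin{lem}\label{lem:weights}
The image of $\xi$ in $\cA$ is a sum of classes of weights $2,\dots,n$.
\end{lem}

\begin{proof}
Let $\bar A_q=C(\bar\G_n^q,\bar\F_p)$, so that $\Spec\bar A_\bullet$ is the \v Cech nerve of $\Spec\bar\F_p\to\cM_n$. Inverting $p$ does not change $K(1)$-local $K$-theory \cite{BCM}. The argument of Lemma~\ref{lem:T} therefore gives
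\[
\cA=\pi_0\Tot\big(L_{K(1)}K(W(\bar A_\bullet)[1/p])\big)^{h\varphi}.
\]
In particular, every isocrystal on $\cM_n$ has a class in $\cA$, and tensor products go to products.

Write $1+e\in\pi_0\bK_1$ for the class of the constant rank one isocrystal with $F=p\varphi$. The class $e$ has rank zero, so it has filtration $2$ in \eqref{eq:galois}. After $p$ is inverted, the transfer $i_*$ becomes canonically null. This nullhomotopy differs from the one used to define $\kappa(\Gamma)$ by the constant loop given by multiplication by $p$. So if $M$ is the isocrystal of $\Gamma$, the image of $\kappa(\Gamma)$ in $\cA$ is $[M]-n-e$. The images of $\kappa(\fg)$ and $\kappa(\LL)$ are $[M\otimes M^\vee]-n^2$ and $[\LL]-1$. Also $[\det M]=[\LL](1+e)$.

Applying algebraic representations of $\GL_n$ to $M$ defines a ring map $\rho\colon R(\GL_n)\to\cA$. It factors through the \'etale $K$-theory of $B\GL_n$ over $\Q$, so it commutes with Adams operations by the splitting principle. The rank zero ideal of $\cA$ is nilpotent, since the cohomological dimensions involved are finite. Thus $\rho$ extends to the completed representation ring $\Z_p[\![c_1,\dots,c_n]\!]$. The indecomposables of this ring have the distinct weights $1,\dots,n$, and we choose each generator $c_i$ to be homogeneous of weight $i$.

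As $1\le i\le p-2$, the class $\rho(c_i)$ has filtration at least $1$. So $\rho(c_ic_j)$ has filtration at least $2$. Its weight $i+j$ lies between $2$ and $2n\le p-1$, and is therefore not $1$ modulo $p-1$. It follows that $\rho(c_ic_j)=0$. Also $[\LL]-1$ has positive filtration, because $[\det M]-1$ does. Hence $e([\LL]-1)=0$.

Combining these formulas, the image of $\xi$ is $\rho(z)$, where
\[
z=(V\otimes V^\vee-n^2)-(V-n)+(\det V-1)
\]
and $V$ is the standard representation. The element $z$ has rank zero and trivial determinant. Modulo products of the $c_i$, it is therefore a linear combination of $c_2,\dots,c_n$.
\end{proof}

\begin{lem}\label{lem:null}
Every map $\bK_1\to\Sigma L_{K(1)}S^0$ is null on the summands of weight $2\le w\le p-2$.
\end{lem}

\begin{proof}
By Galois cohomology, the weight $w$ summand accounts for exactly the homotopy groups of $\bK_1$ in degrees congruent to $2w-1$ modulo $2p-2$. There is an equivalence $\bK_1\simeq L_{K(1)}S^0\vee\Sigma L_{K(1)}S^0\vee\Sigma KU_p$ \cite{DM}. Projection to the last factor identifies our summand with $\Sigma^{2w-1}L$, where $L$ is the $p$-complete Adams summand. Now use the cofiber sequence $L\to\Sigma L_{K(1)}S^0\to\Sigma L$, and the fact that $[\Sigma^dL,L]=0$ unless $2p-2$ divides $d$.
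\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
The adjoint representation has trivial determinant, and $S^\Gamma$ has orientation $\LL$. So $S^{\fg-\Gamma+\LL}$ is orientable, and $J\xi$ lifts to a class $\eta\in(\tau_{\ge2}\mathbf b)^0(\cM_n)$. We show that $\eta=0$.

The Bousfield--Kuhn functor gives $L_{K(1)}\mathbf b\simeq\Sigma L_{K(1)}S^0$. The composite $\bK\to\mathbf b\to\Sigma L_{K(1)}S^0$ factors through $\bK_1$. By Lemmas~\ref{lem:weights} and~\ref{lem:null}, the class $\eta$ maps to zero under
\[
(\tau_{\ge2}\mathbf b)^0(\cM_n)\longrightarrow(\tau_{\ge2}\Sigma L_{K(1)}S^0)^0(\cM_n)\longrightarrow(\Sigma L_{K(1)}S^0)^0(\cM_n).
\]
The second map is injective. Indeed, its kernel is the image of a connecting map from $H^0(\bar\G_n;\pi_0L_{K(1)}S^0)$, and these constant classes lift.

The first map is bijective. Indeed, $\pi_iS^0\to\pi_iL_{K(1)}S^0$ is an isomorphism for $0<i<2p^2-2p-2$. By Rezk's formula \cite[Thm.~1.9]{Rez}, the logarithm acts on $\pi_{2j}KU_p$ by $1-p^{j-1}$. It therefore acts by a unit on the quotient $\pi_{2j-1}L_{K(1)}S^0$ for $j\ge2$. So $\tau_{\ge2}\mathbf b\to\tau_{\ge2}\Sigma L_{K(1)}S^0$ is an isomorphism on homotopy groups through degree $2p^2-2p-2$, which exceeds $n^2+2$.

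Thus $\eta=0$, and $S^{\fg-\Gamma+\LL}$ is the trivial sphere of dimension $n^2-n+1$. Theorem~\ref{thm:I} gives $I\simeq\Sigma^{n^2-n+1}S\langle-\LL\rangle$.

It remains to compare with the determinant sphere of \cite{BBGS}, which is the twist by a $\Z_p^\times$-sphere pulled back along $\det$. For odd $p$ the group $\Z_p^\times$ has $p$-cohomological dimension one, so a $\Z_p^\times$-sphere is determined by its dimension and orientation. The character $\LL^{-1}$ is $\det$ times the unramified character sending Frobenius to $(-1)^{n-1}$. The latter factors through $\Gal(k/\F_p)$ and gives the trivial twist, by Galois descent along $\Sph_p\to\Sph_k$. Hence $\Sigma S\langle-\LL\rangle\simeq S\langle\det\rangle$.
\end{proof}

\begin{rem}
The conclusion of Theorem~\ref{thm:linear} fails for $(n,p)=(1,2)$ and $(2,3)$, where $p=2n$ and $p=2n-1$. For $p<2n$ the proof breaks down at the products $c_ic_{p-i}$, which have weight one. Theorem~\ref{thm:I} still gives a formula for $P_n$ there, but we do not determine its order.
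\end{rem}

\appendix
\section{Versal pairs}\label{app}

Here we prove Proposition~\ref{prop:versal}. The point is to remove the Noetherian hypothesis from Lurie's theorem. By Grothendieck--Messing theory, versality of $(R,G)$ implies that $\Spec R\to\cB_N$ is formally \'etale \cite{Mes,Ill}.

\begin{proof}[Proof of (1)]
Let $Y=\Spec R\times_{\cB_N,\mathrm{Frob}}\cB_N$. A point of $Y$ over an $R$-algebra is a $p$-divisible group $H$ with an isomorphism $H^{(p)}\cong G$. Passing to the kernel of the Verschiebung of $H$, this is the same as a finite locally free subgroup $C\subset G[p]$ such that $C^{(p)}$ is the kernel of the Verschiebung of $G$. So $Y$ is a finitely presented $R$-scheme.

The relative Frobenius $\Spec R\to Y$ is finitely presented, since the Frobenius of $R$ is finite free. It is formally \'etale, since both sides are formally \'etale over $\cB_N$. It is also bijective on geometric points. Hence it is an isomorphism.

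For a second versal pair $R'$, the fiber product $\Spec R\times_{\cB_N}\Spec R'$ is the limit of the affine schemes of isomorphisms $G[p^r]\cong G'[p^r]$, so it is affine. By the preceding paragraph, its relative Frobenius over $R'$ is an isomorphism. It therefore inherits a $p$-basis and a Kodaira--Spencer isomorphism from $R'$.
\end{proof}

\begin{proof}[Proof of (2)]
Let $\cB_{N,r}$ be the algebraic stack of truncated groups of level $r$. The map $\Spec U\to\cB_{N,r}$ is versal at the closed point \cite[Cor.~4.8]{Ill}, and hence flat. It is surjective: over an algebraically closed field every truncated group extends to a $p$-divisible group \cite[Thm.~4.4]{Ill}, that group is determined by the height of its identity component, and every height $1,\dots,N$ occurs on $\Spec U$. So each base change of $\Spec U\to\cB_N$ is a cofiltered limit of faithfully flat affine maps. Flatness over $\cM$ is Landweber's criterion.
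\end{proof}

\begin{proof}[Proof of (3)]
The ring $R$ has almost perfect cotangent complex and $G$ is nonstationary. By \cite[Thm.~3.4.1]{Lur}, $G$ has a spectral deformation ring $\mathbf R$, functorial in $(R,G)$. The ring $\pi_0\mathbf R$ is the classical deformation ring. By Grothendieck--Messing theory, this is a $p$-complete torsion-free lift of $R$. Let $\cO(R)$ be the $p$-completed orientation classifier of the identity component of the universal deformation.

Call $R$ \emph{good} if $\pi_*(\cO(R)/p)$ is even and the natural maps $\omega_G^j\to\pi_{2j}(\cO(R)/p)$ are isomorphisms. By $p$-completeness, $\cO(R)$ is then admissible with $\pi_0\cO(R)/p=R$. The Noetherian ring $U$ is good by \cite[Thm.~6.4.6]{Lur}.

Let $R\to R'$ be a morphism of versal pairs. Then $L_{R'/R}=0$. Also $L_{\mathbf R'/\mathbf R}$ vanishes modulo $p$, since both formal spectra are formally \'etale over the spectral moduli of $p$-divisible groups. The map $\mathbf R'\otimes_{\mathbf R}R\to R'$ is thus an isomorphism on $\pi_0$ with vanishing cotangent complex, and so is an equivalence. Orientation classifiers commute with base change, so
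\[
\cO(R')/p\simeq(\cO(R)/p)\otimes_{\mathbf R}\mathbf R'.
\]

Now use the Postnikov filtration of $\cO(R)/p$. If $R$ is good, its layers are free $R$-modules, and $R'$ is good. If $R\to R'$ is faithfully flat, then $\pi_*(\cO(R')/p)$ is the base change of $\pi_*(\cO(R)/p)$, so goodness of $R'$ implies goodness of $R$. Applying these two observations to $U\to U\sqcup R\leftarrow R$ shows that every versal pair is good.

Finally, let $B$ be as in the statement. The universal properties of the deformation ring and of the orientation classifier give a natural map $\cO(\pi_0B/p)\to B$. It is an isomorphism on $\pi_0/p$, and hence an equivalence.
\end{proof}

\end{document}
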